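# Groups interpretable in free and torsion-free hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to finite index, the groups interpretable in any model of the theory of a non-elementary torsion-free hyperbolic group. They are the products of copies of the model and of centralizers. This proves the two conjectures of Perin, Pillay, Sklinos and Tent, the second in its necessary virtual form. The classification is new already for free groups.

## 1. Introduction

Throughout, Γ is a non-elementary torsion-free hyperbolic group, for example a nonabelian free group of finite rank. Definitions may use parameters.

**Theorem A.** Let G be a group interpretable in a model M of Th(Γ). Then G has a definable subgroup of finite index that is definably isomorphic to

$$M^k\times C_M(c_1)\times\dots\times C_M(c_r)$$

for some k, r ≥ 0 and nontrivial c₁,…,c_r ∈ M.

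The passage to finite index is necessary, since every finite group is interpretable.

**Corollary B.** Let M be a model of Th(Γ).

1. Every group interpretable in M has a definable finite index subgroup that embeds definably in some Mⁿ.
2. No infinite field is interpretable in M.
3. Every infinite definably simple group interpretable in M is definably isomorphic to M.
4. A non-elementary torsion-free hyperbolic group interpretable in Γ is isomorphic to Γ.

**Previous results.** Sela proved that Th(Γ) is stable [S8]. Sklinos proved that free groups do not have the finite cover property [Sk1]. Perin, Pillay, Sklinos and Tent conjectured (2), and (1) without the finite index [PPST, Conjectures 1 and 2]. To my knowledge, the best results towards these conjectures were the following.

- Proper definable subgroups of Γ are cyclic [KM, PPST].
- Free groups define no infinite field [BS] and interpret none. Their interpretable *abelian* groups are internal to centralizers [Sk2].
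- Guirardel and Perin obtained the list in Theorem A for groups whose universe is an irreducible variety over Γ and whose law is given by words [GP]. They pose the classification of definable and interpretable groups as an open problem, even over free groups.

**Method.** The main new tool is Theorem 5.1: independent elementary submodels over a suitable base generate an algebraically closed subgroup, which is an explicit amalgam. It rests on a separation of variables theorem for equations in free groups, Theorem 3.5. These results are related to Sela's analysis of exceptional solutions [S3] and to his duo limit groups [S8]. We also extend the theorem of [Sk1] to every Γ.

Like [Sk1, BS, Sk2], this paper relies on Sela's envelope and elimination theorems from the preprint [S9]. We use the revised elimination theorem, whose list of basic sorts is longer than the one quoted in [Sk1].

## 2. Quoted results

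Let 𝕄 ≻ Γ be a monster model. The operators acl and dcl are taken in 𝕄^eq. A *centralizer* is a group C(c) with c ≠ 1. Centralizers are malnormal and elementarily equivalent to ℤ, and roots are unique. We use standard stability theory freely [Pi, Wa]. Fix an epimorphism π: F → Γ with F free of finite rank.

**Fact 1.** Γ is equationally Noetherian [S7] and stable [S8]. Proper definable subgroups of 𝕄 are abelian [KM, PPST]. Some model Γ₀ of Th(Γ) satisfies Γ₀ ≺ Γ₀∗⟨x⟩ ≺ Γ₀∗⟨x,y⟩ (see [PPST, §2]).

A *tower* T over Γ has distinguished sequences of retractions T → Γ, called test sequences. Subsequences of test sequences are test sequences. A *closure* T̂ is obtained from T by amalgamating finite index abelian overgroups along finitely many nonconjugate maximal abelian subgroups. Maximal abelian subgroups of T and T̂ are malnormal.

**Fact 2 (formal solutions;** [S2, §1], [S7, §2], [He]**).** Suppose a finite system of equations over T becomes solvable in Γ under every term of a test sequence. Then it has a solution in a closure of T to which infinitely many terms of the sequence extend.

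If c ≠ 1 is not a proper power, then T_c = Γ ∗_{⟨c⟩} (⟨c⟩×⟨t⟩) is a tower. Any sequence t ↦ c^{m_k} with m_k → ∞ has a test subsequence.

**Fact 3 (envelopes;** [S9, Theorem 1.5], in the tower formulation of [Sk1, §7], with the bounds of [S3] and [S7, §3]**).** To each formula φ(x,y) one can associate finitely many systems of equations U(x,y,z). Each comes with a positive existential condition and finitely many tuples of words. Call a solution *strict* if it fails the condition. The *fibre* of a strict solution consists of all solutions with the same y and the same conjugacy classes of the listed tuples. Then:

1. The number of fibres over y₀ is bounded independently of y₀.
2. If Γ ⊨ φ(x₀,y₀), then (x₀,y₀) extends to a point of a fibre with the following property. There are a tower T and a solution (x,y₀,z) in T whose images under retractions T → Γ include the whole fibre, and whose images under some test sequence satisfy φ.

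Here U presents a graded completion, "strict" means that the base is rigid or strictly solid, and the conjugacy classes specify its family.

**Fact 4 (imaginaries;** [S9, §2 and Theorems 4.4–4.5], see also [Sk2, §2]**).** Every imaginary e is definable over Γ together with the basic imaginaries in acl(Γe).

We need only the general shape of the basic sorts, and only in Lemma 4.2. A basic imaginary is a tuple, a conjugacy class of a tuple, or a generalized (possibly conjugated) double coset. The last is the class of a tuple (c₁,…,c_r,u₁,…,u_s), with c_i ≠ 1 and each end of each u_j attached to some c_i, under these moves:

- Replace c_i by another nontrivial element of C(c_i).
- Multiply the ends of the u_j by elements of the attached centralizers. The tuple of multipliers ranges over a subgroup parametrized by fixed integer matrices.
- If the sort allows it, conjugate one of certain prescribed disjoint blocks of the c_i, and multiply the attached ends accordingly.

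**Fact 5 (canonical representatives** [RS]**).** For each finite system U(x,p) over Γ there are finitely many sections θ: Γ → F of π, whose values label uniform quasigeodesics, and finitely many systems over F, with the following properties. Solutions of these systems with parameters θ(p) project, by word maps followed by π, to solutions of U(x,p). Every solution of U(x,p) arises this way.

## 3. Separation of variables

A *line* in Fᵈ or Γᵈ is a map m ↦ w(cᵐ) on ℤ, where w is a tuple of one-variable words with coefficients. Fix a finite system U(x,p) and a value of p. Two solutions lie in the same *component* if a chain of lines of solutions joins them. Word maps between solution sets send components into components, and so does π.

We carry along one inequation. Given a word ν(x,q) and a value of q, call a solution in F *nondegenerate* if π(ν(x,q)) ≠ 1.

**Lemma 3.1.** Given U and ν over F, there is κ such that, for all p and q, the component of any nondegenerate solution contains a nondegenerate solution of length at most κ(1+|p|).

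*Proof.* Factor the solution x through the graded Makanin–Razborov diagram [S1, §§9–11]. It is a composition of modular automorphisms and quotient maps along one of finitely many resolutions, followed by a homomorphism from the terminal group. That group is the free product of a free group and a rigid or solid group containing the parameters.

The restriction s to the latter factor is not flexible, and can be taken shortest in its modular orbit. Then |s| ≤ κ₀(1+|p|) for a constant κ₀, since otherwise such homomorphisms would form a flexible sequence.

Vary the modular automorphisms and the values of the free generators. This gives a set W of word maps, depending only on the resolution, with x ∈ W(s). The set W(s) lies in one component. Indeed, Dehn twists, conjugations of free factors, elementary automorphisms of abelian vertex groups and changes of a free generator all move a homomorphism along a line.

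By Noetherianity of Γ, the equations π(ν(w(s),q)) = 1 for w ∈ W, in the unknowns π(s), π(q), are equivalent to finitely many of them. Hence w(s) is nondegenerate for some w in a fixed finite set. ∎

Let 𝒮 be the structure with sorts F, Γ, ℤ, ℝ, ℚ(t) and all relations. For the rest of this section, 𝒮 ≺ K ≺ 𝔾, and K contains infinite integers. We use the same letters for their group sorts. Lengths, components and Lemma 3.1 transfer to K and 𝔾. "Finite" always means standard finite.

Let 𝔠 ⊇ ℤ be a convex subgroup of the integers of 𝔾. A group element is *𝔠-small* if its length lies in 𝔠. We use the condition

(∗) if λ ∈ 𝔠 and μ > 𝔠, some integer of K lies between λ and μ.

For positive infinite ε ∈ K, both O(ε) and o(ε) satisfy (∗). Taking standard parts shows that O(ε) ⊆ K + o(ε).

**Lemma 3.2.** Work in the sort F or Γ, and assume (∗). Let H be a group of small elements containing all small elements of K. Every word in K ∪ H can be rewritten as

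$$z_0v_1z_1\cdots v_rz_r,\qquad z_i\in H,\quad v_i\in K\text{ not small},$$

so that the length of the product is congruent to Σ|v_i| modulo 𝔠. The rewriting uses only relations of K, relations of H, and relations [k,y] = 1 where k ∈ K and y ∈ H commute with a common small c ∈ K∖{1}.

In particular, these relations present ⟨K,H⟩, its lengths lie in K+𝔠, and its small elements lie in H.

*Proof.* Modulo 𝔠 the Cayley graph is a tree. Write (·|·) for the Gromov product at 1. For a large constant κ and all R ≥ 1, the set

$$Y(u,R)=\{y:\ |y|\le 2R,\ (u|yu)\ge\kappa R\}$$

is commutative. This is Paulin's argument: the commutators [y₁,y₂ʲ], for j in a fixed large range, move a suitable point of [1,u] by a bounded amount, so two of them coincide.

Rewrite the word with r minimal. Consider a turn v_i z_i v_{i+1} = u⁻¹zv whose overlap (u|zv) is not small. By (∗), choose R ∈ K with |z| ≤ R and (u|zv) ≥ 2κR. A shortest element z₀ satisfying these two inequalities can be chosen in K, and it is small. Then y = zz₀⁻¹ lies in Y(u,R), and y ∉ K by minimality of r. A shortest nontrivial c ∈ Y(u,R) can also be chosen in K. It is small and commutes with y. Replace z, v by y, z₀v.

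Modulo 𝔠, the set C(c) is a geodesic through 1, fixed pointwise by y. The projections of u and v to it lie in K. Let k be the median of 1 and these projections, and replace u, v by k⁻¹u, k⁻¹v. This only removes an initial segment from each, so it creates no overlap at other turns.

Suppose the overlap at this turn is still not small. Then the projection p of the new u is small. Repeat the argument of the second paragraph with R much larger than |c|+|p|. We get y = y′z₀′, where z₀′, c′ ∈ K and 1 ≠ y′ ∈ Y(u,R) ∩ C(c′).

Since [1,u] leaves C(c) at p, no nontrivial element of C(c) lies in Y(u,R). So C(c′) ≠ C(c), and y is the only element of C(c) ∩ C(c′)z₀′. This gives y ∈ K, a contradiction.

Thus all overlaps can be made small, and the word becomes geodesic modulo 𝔠. ∎

From now until the end of the section we work in the sort F. View solutions as homomorphisms h from a group with a finite triangular presentation, some of whose generators are parameters. Let Δ be the disjoint union of intervals labelled by the reduced words h(x), one for each generator x.

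Each relator spans a tripod, whose legs give isometries between subintervals of Δ. Call these *bands*. Let Δ₀ be a finite union of intervals containing the parameter intervals. Let Δ_n be the set of points joined to Δ₀ by at most n bands.

**Lemma 3.3.** Suppose h is nondegenerate, ε is infinite, and |Δ∖Δ_n| = O(ε) for some finite n. Then, for some finite m ≥ n, the component of h contains a nondegenerate solution obtained as follows. Finitely many subwords, whose union agrees with Δ∖Δ_m up to length o(ε), are replaced by words of length o(ε). In each relator triangle, unreplaced subwords matched by a band remain o(ε)-close.

*Proof.* Restrict the bands to Δ∖Δ_n, rescale by 1/ε, and take standard parts. This gives a finite system of isometries of real intervals. By Imanishi's theorem [GLP, Theorem 3.1], it splits into finitely many families of finite orbits and minimal components.

It follows that the saturation of a finite union of intervals is reached, up to a finite set, in finitely many steps. In a minimal component this follows by compactness from density of orbits, including the one-sided orbits of endpoints. Applying this to Δ_{n+1}∖Δ_n gives m with |Δ_{m+1}∖Δ_m| = o(ε).

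Fill the gaps of length o(ε) in Δ∖Δ_m, and discard its components of length o(ε). Call the resulting intervals J₁,…,J_s. Their union is band-invariant up to o(ε).

Consider a tripod modulo o(ε). Each connected component of the image of the J_i meets a given side in a single J_i, in a point, or not at all. Cut the relator disc along arcs of length o(ε) at the ends of these components. Each resulting region either involves no J_i, or is bounded only by some J_i and words of length o(ε).

The regions of the second kind form a system of equations in the J_i with parameters of length o(ε). Any solution gives a solution of the original system, in which the other regions are unchanged. Apply Lemma 3.1 to this system. ∎

The following consequence is close to results of [S3, §1].

**Corollary 3.4.** The component of a nondegenerate solution contains a nondegenerate solution in the group generated by F and the prefixes of the parameters.

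*Proof.* Take a nondegenerate solution of least total length in the component, and let Δ₀ consist of the parameter intervals. The numbers |Δ∖Δ_n| are nonincreasing and lie in a finitely generated ordered group. So they eventually have the same order of magnitude ε. If ε were infinite, Lemma 3.3 would shorten the solution. Thus ε is finite, which gives the claim. ∎

**Theorem 3.5.** Let 𝔰 be a convex subring of the integers of 𝔾, and S the group of 𝔰-small elements. Let U(x,a,b) be a finite system with a in S and b in K. The component of any nondegenerate solution in 𝔾 contains a nondegenerate solution in ⟨K,S⟩. The coefficients q of the inequation may be arbitrary in 𝔾.

*Proof.* **Preparation.** Embed F in SL₂(ℚ(t)) by sending its basis to rational conjugates of diag(t,t⁻¹) with pairwise distinct eigenlines. Then |w| is the largest order of a pole at 0 of an entry of w.

In particular 𝔾 is linear, hence equationally Noetherian. Among the nondegenerate points x of the component, choose one for which the set of equations over K satisfied by (x,a) is maximal. Enlarge U and b so that U, as a system in (x,a), is equivalent to that set. Include all constants in b.

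Let Φ be the set of nondegenerate points in the component of this solution for the new system. By maximality, all members of Φ satisfy the same equations over K.

View them as homomorphisms h from the group L presented by U. Let Λ(h) be the rational span of the lengths of elements of h(L). These lengths lie in the value group of the field generated by the matrix entries. By Abhyankar's inequality, dim Λ(h) is at most four times the number of generators of L.

**Charts.** Let I be the union of the segments [1,b_j]. A *chart* consists of a finite generating set Σ of L and a tuple v = (v_γ,v′_γ)_{γ∈Σ} of points of I ∩ K. The *coordinates* of a solution h are the elements v_γ⁻¹h(γ)v′_γ.

Let E(v) be the least nonnegative integer E, if one exists, with the following property. For all values of a and q, the component of every nondegenerate solution contains one whose coordinates have length at most E+|a|². For fixed Σ, this partial function is definable in K.

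*Claim.* Suppose 𝔠 ⊇ 𝔰 satisfies (∗), and some h ∈ Φ has 𝔠-small coordinates z. Then:

1. E(v) is defined and belongs to 𝔠.
2. The lengths of elements of h(L) lie in K+𝔠.
3. All members of Φ with 𝔠-small coordinates have the same length function modulo 𝔠.

Apply Lemma 3.2 to the group H generated by z, a and the small elements of K. This gives (2). It also gives a finite system U′(z,a,p), with p small and in K, that holds at h and implies U. The commutation relations in that lemma follow from [y,c] = 1 by commutative transitivity.

Conversely U implies U′, because U implies all equations over K satisfied by h. Lemma 3.1 applied to U′ now gives E(v) ≤ κ(1+|p|)+κ², proving (1).

The geodesic form of h(g) in Lemma 3.2 is an equation over K, so it holds for every h′ ∈ Φ. If h′ has small coordinates, this gives |h′(g)| ≤ |h(g)| modulo 𝔠. Symmetry proves (3).

**An extremal choice.** Consider triples (h,v,𝔠) in which h ∈ Φ has 𝔠-small coordinates in the chart v. We require that 𝔠 be either all the integers, or o(ε₀) for some ε₀ ∈ K∖𝔰. Such triples exist. Choose one maximizing the dimension of Λ(h) modulo 𝔠.

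Choose a positive infinite ω ∈ K with ωE(v) ∈ 𝔠. Working in K and keeping Σ fixed, choose a chart v¹ minimizing

$$\omega E(v^1)+d(v,v^1).\tag{1}$$

This penalization is borrowed from Ekeland's variational principle. Put ε = E(v¹). Both ε and d(v,v¹) lie in 𝔠.

There is h₁ ∈ Φ whose v¹-coordinates have length at most ε+|a|². If ε ∈ 𝔰, we are done. Suppose ε ∉ 𝔰, so that 𝔰 ⊆ o(ε).

**Improving the chart.** Present L on Σ, a and b. Triangulate the presentation by adding generators that are products of two earlier ones.

Let Δ₀ consist of the parameter intervals and, for each γ ∈ Σ, the parts of [1,h₁(γ)] lying in

$$[1,v^1_\gamma]\ \cup\ h_1(\gamma)[1,v'^{\,1}_\gamma].$$

The rest of each γ-interval has length O(ε). Hence |Δ∖Δ_n| = O(ε) for some finite n. Lemma 3.3 gives h₂ ∈ Φ, whose v¹-coordinates still have length O(ε).

Up to o(ε), the unreplaced subwords are joined by bands to Δ₀. So the new path from 1 to h₂(γ) lies within o(ε) of finitely many h₂(L)-translates of I. Passing from each translate to the next, we see that L has a finite generating set Σ′ with

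$$d(h_2(g)I,I)=o(\varepsilon)\qquad(g\in\Sigma').$$

Closest points of these two trees can be chosen among the vertices of the finite tree spanned by their endpoints. By Claim (2), applied with O(ε), the corresponding points of I have lengths in K+O(ε) = K+o(ε). They are therefore o(ε)-close to I ∩ K. So h₂ has o(ε)-small coordinates in some chart on Σ′.

The v-coordinates of h₂ are 𝔠-small. By Claim (3), Λ(h₂) and Λ(h) have the same dimension modulo 𝔠. By maximality, the dimension of Λ(h₂) modulo o(ε) is no larger. Thus

$$\Lambda(h_2)\cap\mathfrak c\subseteq o(\varepsilon).$$

For γ ∈ Σ, the distance d(h₂(γ)I,I) belongs to Λ(h₂) and is O(ε). It is therefore o(ε). Project v¹_γ to h₂(γ)I, and project the result back to I. This gives closest points of the two trees, within O(ε) of v¹_γ and of h₂(γ)v′¹_γ.

Approximate the corresponding points of I by points of I ∩ K, to within o(ε). We obtain a chart v² on Σ, with d(v¹,v²) = O(ε), in which h₂ has o(ε)-small coordinates. Claim (1) gives E(v²) = o(ε). Since ω is infinite, v² gives a smaller value in (1) than v¹, a contradiction. ∎

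## 4. Simple imaginaries

Call an imaginary *simple* if it is one of the following:

- a finite tuple of elements;
- the conjugacy class of a finite tuple;
- the conjugacy class of a centralizer C(x).

In the last case, its representatives are the nontrivial elements of the conjugates of C(x).

**Lemma 4.1.** The fibres of Fact 3 are unions of components. Suppose φ(Γ,y₀) represents only finitely many elements of a simple sort. Then the imaginary represented by x is constant, wherever defined, on each fibre provided by Fact 3(2).

*Proof.* Tuples of a tower T that are conjugate in a closure T̂ are conjugate in T. Indeed, in the amalgam defining T̂, a conjugator between nontrivial tuples of T has the form tαt′. Here t, t′ ∈ T, and α lies in an abelian vertex group and centralizes the intermediate tuple.

Likewise, if 1 ≠ x ∈ T commutes with a T̂-conjugate of c ∈ T, it commutes with a T-conjugate of c. This is because a power of that T̂-conjugate lies in T.

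Together with Fact 2, this shows that a simple imaginary constant along a test sequence is constant under all retractions for which it is defined. Passing to a subsequence on which it is constant proves the second assertion.

For the first, let m ↦ w(cᵐ) be a line of solutions that is strict at m = 0. We may assume c is not a proper power. Suppose it fails to be strict at m = k! for infinitely many k. By Fact 2, the positive existential condition holds in a closure of T_c.

The exponents m for which t ↦ cᵐ extends to this closure form a coset of some Nℤ. This coset contains infinitely many factorials, so it contains 0. That contradicts strictness at 0.

Thus the line is strict at k! for all large k. By Fact 3(1), infinitely many of these points lie in one fibre. The conjugacy classes defining that fibre are constant along a test sequence of T_c, hence on the whole line. Finally, strictness is a property of the family, so this argument applies at every point of a fibre. ∎

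**Lemma 4.2.** Let Γ ≤ A ≤ 𝕄 and let e be an imaginary. Suppose:

1. Elements of A that are conjugate in 𝕄 are conjugate in A.
2. C(a) = C_A(a)·C(a)ⁿ for all 1 ≠ a ∈ A and n ≥ 1, where C(a)ⁿ is the subgroup of nth powers.
3. Every simple imaginary in acl(Ae) has a representative in A.

Then e ∈ dcl(A).

*Proof.* By Fact 4 and (3), we may assume that e is a generalized double coset, represented by (c_i,u_j).

By (3), C(c_i) is conjugate to C(a_i) for some a_i ∈ A. Normalize c_i to be the unique conjugate of a_i in C(c_i). The tuple of c_i in each block, or its conjugacy class, is now definable over Ae. By (3) we may therefore fix all c_i in A. Any remaining freedom to conjugate a block is conjugation by a centralizer, and can be included among the multipliers.

Let the ends of u_j be attached to c_i and c_l. The conjugacy class of (c_i, u_j c_l u_j⁻¹) is definable over Ae. By (3) and (1), u_j ∈ C(c_i)a′_jC(c_l) for some a′_j ∈ A.

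Identify conjugate centralizers using elements of A. Then e is interdefinable over A with an element of a product of centralizers, modulo a subgroup parametrized by integer matrices. By Smith normal form, it is interdefinable with a tuple from groups C(a) and C(a)/C(a)ⁿ, with a ∈ A. Entries of the first kind lie in A by (3). Entries of the second kind have representatives in A by (2). ∎

The next proof follows the strategy of [Sk1].

**Corollary 4.3.** Th(Γ) does not have the finite cover property.

*Proof.* By stability, it suffices to bound the finite sets in each definable family of imaginaries. For simple sorts, Lemma 4.1 and Fact 3(1) give a bound.

If some other family has no bound, an ultrapower of Γ contains an infinite pseudofinite interpretable set X. Take a countable model A ⊇ Γ over which X is defined, and e ∈ X∖A^eq. Lemma 4.2 gives a simple imaginary in acl(Ae)∖A^eq.

That imaginary lies in the image of X under an A-definable relation with boundedly many values at each point. This image is an infinite pseudofinite subset of a simple sort, a contradiction. ∎

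## 5. Independent models

Fix a nonprincipal ultrafilter 𝒰 on ℕ. Call M₀ ≺ 𝕄 *good* if it is isomorphic over Γ to Γ^𝒰. Every countable set lies in a good model.

Given M₀, let the C_i represent the conjugacy classes of the centralizers C(c) ≤ 𝕄 with c ∈ M₀∖{1}. Let 𝔻 be generated by M₀ and all the C_i.

**Theorem 5.1.** Let M₀ be good, and let M₁,…,M_n ⊇ M₀ be models independent over M₀. Put N = ⟨M₁,…,M_n⟩.

(a) Every simple imaginary in acl(N) has a representative in N. In particular, acl(N) ∩ 𝕄 = N. Every finite system of equations over N that is solvable in 𝕄 is solvable in N.

(b) N is the amalgam of the M_k over M₀, modulo the relations [C_{M_k}(c),C_{M_l}(c)] = 1 for c ∈ M₀∖{1}. Moreover, C_N(c) = C_{M₁}(c)⋯C_{M_n}(c).

(c) Statement (a) also holds for 𝔻. This group is the star-shaped amalgam with centre M₀, leaves C_i, and edge groups C_i ∩ M₀.

*Proof.* Let 𝔾_n consist of the 𝒮-valued functions of (i₀,…,i_n). Two functions are identified if they agree for 𝒰-almost all i₀, for 𝒰-almost all i₁, and so on, in this order.

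Let 𝔾_k consist of the functions of (i₀,…,i_k), and K_k of the functions of (i₀,i_k). These are elementary substructures. Identify the Γ-sort of 𝔾₀ with M₀. They have the following properties.

- The integers of 𝔾_k form a convex subring 𝔰_k. Since balls in F and Γ are finite, the 𝔰_k-small elements are exactly those of 𝔾_k. Also K_k ∩ 𝔾_{k−1} = 𝔾₀.
- Condition (∗) holds for K_k ≺ 𝔾_k and 𝔰_{k−1}. Indeed, for each i₀, countably many infinite integers of ℕ^𝒰 have an infinite lower bound.
- The type of 𝔾_{k−1} over K_k is finitely satisfiable in 𝔾₀. So the K_k are independent over M₀.
- Each K_k realizes all types over M₀ in finitely many variables.

The last property is Poizat's argument for beautiful pairs [Po]. By Corollary 4.3, consistency of a defining scheme for finitely many formulas is a definable condition on its parameters. Every type over Γ is realized in Γ^𝒰. Now apply Łoś's theorem and ℵ₁-saturation to the ultrapower (K_k,M₀) of the pair (Γ^𝒰,Γ).

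It suffices to prove (a) and (b) for M_k = K_k. Indeed, any finite tuples a_k ∈ M_k are jointly conjugate over M₀ to tuples in the K_k. Each assertion asks for further finite tuples u_k in the respective models satisfying some formula with the a_k. For (a), we ask for representatives of all the finitely many conjugates of the imaginary.

With the other independent types fixed, this formula is an M₀-definable condition on (a_k,u_k). By elementarity, we can choose the u_k in M_k one at a time.

**(a)** Consider a system with parameters in the K_k, and a solution in 𝔾_n satisfying a given inequation. We show that its component contains a point of N satisfying that inequation. By Fact 5, we may work in F.

Theorem 3.5, applied with K_n and 𝔰_{n−1}, gives such a solution w(u,v) with u in 𝔾_{n−1} and v in K_n. By Lemma 3.2, u satisfies a finite system, with parameters in K₁,…,K_{n−1}, which implies that w(u,v) is a solution.

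Apply Theorem 3.5 to that system inside 𝔾_n, now with K_{n−1} and 𝔰_{n−2}, and continue. We end with a solution in N. This proves the assertion about equations.

Now let e ∈ acl(N) be simple. Apply what we have proved to the envelope of an algebraic formula for e, starting from a point of the fibre given by Fact 3(2). For a conjugacy class of centralizers, use the inequation x ≠ 1. By the transfer of Lemma 4.1, the resulting point of N represents e.

**(b)** Argue by induction, applying Lemma 3.2 in the sort Γ with K = K_n and H = ⟨K₁,…,K_{n−1}⟩. If t ∈ C_N(c), then |t| ∈ K_n+𝔰_{n−1}. So k⁻¹t is small for some k ∈ C_{K_n}(c), and hence lies in C_H(c). This proves the centralizer formula. The presentation then follows from the same lemma.

**(c)** Realize the finitely many parameters in K₁, and use Corollary 3.4 instead of Theorem 3.5. Prefixes of θ(m), for m ∈ M₀, project into M₀. Prefixes of θ(t), for t ∈ C(c), project to within O(|c|) of C(c), and hence into 𝔻. The proof of (a) now applies.

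Finally, elements of C_i ∩ K₁ outside M₀ are not 𝔰₀-small. The axes of distinct M₀-conjugates of the C_i have small overlaps. Thus a reduced word of the stated amalgam is geodesic modulo 𝔰₀, and so is nontrivial. ∎

## 6. The classification

Until the proof of Theorem A, G is a connected group, type-definable over a countable subset of a good model M₀. For g generic over M₀, put

$$A(g)=\operatorname{acl}(M_0g)\cap\mathbb M.$$

A *character* is an M₀-definable homomorphism G → 𝕄. When we write g = g₁⋯g_n, the g_k are independent generics, and the M_k ∋ g_k are models independent over M₀.

If g is definable over M₀ and the values χ₁(g),…,χ_k(g) of some characters, then (χ₁,…,χ_k) is injective. Indeed, let h lie in the kernel and take g generic over M₀h. Then g and gh have the same type and the same values, so they are equal.

The next lemma is a form of Ziegler's stabilizer lemma [Zi].

**Lemma 6.1.** If g = g₁g₂ and z ∈ A(g) ∩ M₁M₂, then z = mχ(g) for some m ∈ M₀ and some character χ.

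*Proof.* Write z = uv with u ∈ M₁ and v ∈ M₂. Put p = (g₁,u) and q = (g₂,v) in G×𝕄, and let q′ be an independent copy of q.

Both pq and pq′ realize r = tp(g,z/M₀), and each is independent from (q,q′). So q⁻¹q′ belongs to the right stabilizer of r. That stabilizer therefore projects onto G.

The kernel of this projection is finite, because z is algebraic over M₀g. Since 𝕄 is torsion-free, the stabilizer is the graph of a character χ. For h generic over M₀g, the pair (gh,zχ(h)) realizes r. Hence zχ(g)⁻¹ ∈ A(g) ∩ A(gh) = M₀. ∎

**Lemma 6.2.** For a centralizer C, there are only boundedly many definable homomorphisms G → C, even with arbitrary parameters.

*Proof.* Assume C is defined over M₀. Let f be defined over M₂ ⊇ M₀, and let x be generic in an independent model M₁. By Theorem 5.1, f(x) = yy₂ with y ∈ M₁ and y₂ ∈ M₂.

For an independent copy (x′,y′) of (x,y), we get f(xx′⁻¹) = yy′⁻¹. Thus tp(x,y/M₀) determines f on a generic element, and hence everywhere. ∎

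We use the following observation twice. Suppose an acylindrical amalgam contains a subamalgam with the same edge groups. Hyperbolic elements of the subamalgam have cyclic centralizers. Any conjugator between two of them lies in the subamalgam, because it carries an edge of one axis to an edge of the other.

Also, if C_{A(g)}(a) is cyclic, its generator has no proper root in 𝕄. Condition (2) of Lemma 4.2 then holds for a.

**Proposition 6.3.** If every simple imaginary in acl(M₀g) has a representative in 𝔻, then G embeds definably in a finite product of centralizers.

*Proof.* Put A = A(g), and consider the Bass–Serre tree of 𝔻. A turn at a vertex of type C_i determines an element of C_i/(C_i ∩ M₀).

The turns in the normal form of an element of A are fixed by all automorphisms over acl(M₀g). So their representatives have bounded orbits, and lie in A. Thus A is the subamalgam with leaves C_i ∩ A.

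Let x in 𝔻 represent a simple imaginary e ∈ acl(M₀g) of one of the two conjugacy sorts. If ⟨x⟩ is elliptic, then e has a representative in M₀, or a unique representative in some C_i. In both cases it has one in A.

Otherwise, conjugate x so that the minimal subtree of ⟨x⟩ contains the base vertex. The turns of this subtree at leaf vertices form a countable set, which depends only on e by Theorem 5.1(c). Their representatives again lie in A, so x lies in A. This proves condition (3) of Lemma 4.2.

For hyperbolic elements, conditions (1) and (2) follow from the observations above. For elliptic elements, they follow from M₀ ≺ 𝕄 and malnormality of the C_i. Hence g ∈ dcl(A).

By Theorem 5.1(a,b), each t ∈ C_i ∩ A lies in M₁M₂. By Lemma 6.1, t = mχ(g). Comparing two independent copies of (g,t) shows that χ takes values in C_i. Finitely many of these characters determine g, and give the embedding. ∎

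The next proof adapts the permutation argument of [PPST, Sk2].

**Proposition 6.4.** If G is abelian, it embeds definably in a finite product of centralizers.

*Proof.* Let e ∈ acl(M₀g) be simple. Choose n ≥ 5 larger than the number of its conjugates over M₀g. Write g = g₁⋯g_n, with all the pairs (M_k,g_k) of the same type.

The symmetric group acts on N = ⟨M₁,…,M_n⟩ by elementary maps fixing g. Its alternating subgroup Alt(n) must fix e.

Put D_k = ⟨M₀, C_i ∩ M_k : all i⟩ and D = ⟨D₁,…,D_n⟩. By Theorem 5.1(b), N is the star-shaped amalgam with centre D, leaves M_k and edge groups D_k. Give its noncentral vertices the corresponding indices k. Let x in N represent e.

If e is a tuple, the index sequences of its normal forms are fixed by Alt(n). They are therefore empty, and x lies in D.

Suppose e is in a conjugacy sort. If ⟨x⟩ contains a hyperbolic element, Alt(n) preserves the index sequence along its axis, up to isometries of ℤ. All indices must occur in this sequence. So Alt(n) is a subquotient of the infinite dihedral group, which is impossible.

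Hence ⟨x⟩ is elliptic. If it fixes no central vertex, it fixes exactly one vertex. The index of that vertex is an invariant of e, which again contradicts invariance under Alt(n).

Thus e has a representative in D ≤ 𝔻. Apply Proposition 6.3. ∎

Recall that a stationary type is *foreign* to a definable set if, over every model defining both, its nonforking realizations are independent from all tuples in that set.

**Proposition 6.5.** If the generic type of G is foreign to all centralizers, then G is definably isomorphic to 𝕄ᵏ for some k.

*Proof.* **Step 1: amalgams.** Choose M_k locally atomic over M₀g_k, which is possible in a countable stable theory. We claim that C_{M_k}(c) = C_{M₀}(c) for all c ∈ M₀∖{1}.

A new element t would be independent from g_k, so tp(t/M₀g_k) would be finitely satisfiable in M₀. But local isolation gives a formula in that type which excludes all elements of M₀. This proves the claim.

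It follows that M₀ is malnormal in M_k. By Theorem 5.1(b), the M_k generate their free amalgam over M₀.

**Step 2: g ∈ dcl(A(g)).** Write g = g₁g₂. Put A_k = A(g_k) and B = A₁ ∗_{M₀} A₂.

Let α be an automorphism fixing acl(M₂g₁) pointwise, such that α(M₁) is independent from M₁M₂ over M₀g₁. Choose a model M₁⁺ containing M₁ and α(M₁) and independent from M₂ over M₀. Since M₂ enlarges no centralizer of M₀, we still have ⟨M₁⁺,M₂⟩ = M₁⁺ ∗_{M₀} M₂.

Let x in M₁ ∗_{M₀} M₂ represent a simple imaginary e ∈ acl(M₀g). If ⟨x⟩ is elliptic and e is in a conjugacy sort, then e ∈ M_k^eq ∩ acl(M₀g) = M₀^eq for some k. In the other conjugacy cases, conjugate x so that its minimal subtree contains the base edge.

Since α fixes e, Theorem 5.1(a) shows that the minimal subtree of α(x) is a translate of that of x. If e is a tuple, we simply have α(x) = x. In either case, for each M₁-syllable u of x, the double coset M₀α(u)M₀ is that of a turn in the tree of M₁ ∗_{M₀} M₂. Hence α(u) ∈ M₁ ∩ α(M₁) = A₁, so u ∈ A₁.

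The same holds for M₂-syllables. So e has a representative in B. In particular,

$$A(g_1g_2)\subseteq A(g_1)*_{M_0}A(g_2).\tag{2}$$

Apply (2) also to g₂ = g₁⁻¹g and g₁ = gg₂⁻¹. This gives B = A(g) ∗_{M₀} A_k for k = 1, 2. Since A₁ is independent from g, finite satisfiability in M₀ gives:

(†) A formula over acl(M₀g) with a solution in B has a solution in A(g).

This proves condition (3) of Lemma 4.2 for A(g). For hyperbolic elements, (1) and (2) follow from our observations on subamalgams and (†).

An elliptic element of A(g) is B-conjugate into some A_k. Since B = A(g) ∗_{M₀} A_k, it is B-conjugate into M₀. By (†), it is A(g)-conjugate into M₀. So (1) and (2) hold for elliptic elements too, and g ∈ dcl(A(g)).

**Step 3: A(g) is generated by M₀ and values of characters.** The counting here is modelled on Kan's theorem on cogroups [Ka].

For z ∈ A(g)∖M₀, let σ(z) be the alternating sequence of indices 1, 2 in its normal form in (2). All generic factorizations of g have the same type over acl(M₀g), so σ(z) is well defined. Both indices occur, because A(g) ∩ A(g_k) = M₀.

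Write g = g₁g₂g₃. We can compute the threefold normal form of z by starting from (g₁,g₂g₃) or from (g₁g₂,g₃), and expanding syllables by (2). Neither expansion causes cancellation.

Count the syllables of index 3. The second computation gives one for each 2 in σ(z). The first gives at least one for each such 2. Hence every syllable v of index 2 has exactly one 2 in σ(v). Symmetrically, every syllable v of index 1 has exactly one 1 in σ(v). Thus all syllables v of z satisfy

$$\sigma(v)\in\{12,\ 21,\ 121,\ 212\}.$$

We show that any v ∈ A(g) with one of these patterns lies in the group generated by M₀ and the values χ(g). Lemma 6.1 handles 12, and inversion handles 21.

Suppose v = uv′u′ has pattern 121. The first threefold expansion has index 1 only at its two ends. The second has pattern σ(u) 3 σ(u′). Thus σ(u) = 12 and σ(u′) = 21.

By Lemma 6.1, after conjugating characters if necessary, u = χ(g₁)m and u′ = m′χ′(g₁)⁻¹. Therefore

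$$\chi(g)^{-1}v\,\chi'(g)=\chi(g_2)^{-1}mv'm'\chi'(g_2)\in A(g)\cap A(g_2)=M_0.$$

The pattern 212 is symmetric.

Applying this to its syllables, we see that z is a word in M₀ and values χ(g₁), χ(g₂). Substitute χ(g₂) = χ(g₁)⁻¹χ(g). By finite satisfiability, replace the elements χ(g₁) by elements of M₀. This completes Step 3.

**Step 4.** By Steps 2 and 3, characters embed G in some 𝕄ᵏ. Take k minimal. By Fact 1, each coordinate image is either 𝕄 or abelian. Foreignness excludes a nontrivial abelian image, so every coordinate is onto.

By minimality, G meets each factor in a nontrivial type-definable normal subgroup of that factor. Such a subgroup cannot be abelian, so it is the whole factor. Hence G ≅ 𝕄ᵏ. ∎

**Lemma 6.6.** Every definable automorphism of a model of Th(Γ) is inner.

*Proof.* For each formula this is a first-order statement, so we may work in the model Γ₀ of Fact 1. A definable automorphism α extends to Γ₀∗⟨x,y⟩. It commutes with all automorphisms fixing Γ₀, and α(x) = w(x) for some w ∈ Γ₀∗⟨x⟩.

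Thus w(xy) = w(x)w(y). Comparing reduced words gives w(x) = mxm⁻¹. For γ ∈ Γ₀, we conclude that α(γ) = w(x)⁻¹w(xγ) = mγm⁻¹. ∎

**Proof of Theorem A.** It suffices to work in 𝕄, since the existence of parameters for a given definable isomorphism is first-order. Let H be the connected component of G. Let H′ be the smallest type-definable subgroup containing all commutators of H.

The group H′ is connected. Indeed, let H₁ ≤ H′ be relatively definable of finite index. By Baldwin–Saxl we may assume it is normal in H. Conjugacy classes in H/H₁ are finite, so connectedness makes H/H₁ abelian. Hence H₁ = H′.

We claim that the generic type of H′ is foreign to all centralizers. Otherwise, by Hrushovski's theorem [Pi, 7.4.7; Wa, §3.1], H′ has an infinite quotient internal to a centralizer. Over a suitable good model, a generic of that quotient is definable over 𝔻. Theorem 5.1(c) and Proposition 6.3 then give a nontrivial definable homomorphism f: H′ → C to a centralizer.

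By Lemma 6.2, the stabilizer of f under conjugation by H has bounded index. It is type-definable, so it equals H. It follows that (x,y) ↦ f([x,y]) is a homomorphism in each variable.

The map x ↦ f([x,·]) has bounded image by Lemma 6.2, and its kernel is type-definable. So it is trivial. Then f kills all commutators, and hence H′. This contradiction proves the claim.

By Proposition 6.5, H′ ≅ 𝕄ᵏ. Conjugation by H permutes the factors, since they are the minimal nontrivial definable normal subgroups. By connectedness it preserves each factor, and by Lemma 6.6 it acts by inner automorphisms. Hence

$$H=H'\times C_H(H').$$

The second factor is isomorphic to H/H′, so it is connected and abelian. By Proposition 6.4, it embeds in a product C₁×⋯×C_s of centralizers.

By compactness, the resulting embedding of H extends to a definable finite index subgroup of G. Its image is 𝕄ᵏ×Z for a definable subgroup Z ≤ C₁×⋯×C_s.

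In Γ, centralizers are infinite cyclic. So every subgroup of such a product projects isomorphically onto a finite index subgroup of some subproduct. Corollary 4.3 bounds this index in definable families, and hence the same holds for Z in 𝕄.

The projected subgroup contains all nth powers of the subproduct, for some n. These form a finite index subgroup definably isomorphic to the subproduct. This proves the theorem. ∎

**Proof of Corollary B.** Part (1) is immediate.

An infinite abelian interpretable group has k = 0 and r > 0, so it has a proper definable subgroup of finite index. The additive group of an infinite stable field has none. This proves (2).

An infinite definably simple group has no proper definable subgroup of finite index. It is therefore itself a product as in Theorem A, and simplicity forces k = 1 and r = 0. This proves (3).

In (4), hyperbolicity and non-elementarity force k = 1 and r = 0. The finite index copy of Γ is normal, since Γ has no proper definable subgroup of finite index. By Lemma 6.6, the whole group is the direct product of Γ and a finite group. That finite group is trivial by torsion-freeness. ∎
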